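\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\allowdisplaybreaks[1]

\begin{document}
\title[Minimal mass blowup for fractional Schr\"odinger equations]{Classification of minimal mass blowup solutions of\\ mass critical fractional Schr\"odinger equations}
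\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider radial $L^2$ solutions of the focusing mass critical fractional Schr\"odinger equation in $\R^{1+d}$, $d\ge2$, with L\'evy index $2d/(2d-1)<\al<2$ and mass at most that of the ground state. We show that a solution which scatters in neither time direction is a solitary wave, and we construct a solution which blows up in finite time. For $d<2\al$ we prove that, up to symmetries, there are no other non-scattering solutions. The equation has no pseudoconformal symmetry, and the data need no regularity or decay beyond $L^2$.
\end{abstract}

\maketitle

\section{Introduction}

Laskin's path integral over L\'evy flights \cite{las} leads to Schr\"odinger equations in which the Laplacian is replaced by the nonlocal operator $H=(-\Delta)^{\al/2}$. This paper is about the focusing mass critical problem
\begin{equation}\label{eqn}
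iu_t=Hu-F(u),\qquad F(u)=|u|^\si u,\quad \si=\frac{2\al}d,\qquad u(0)\in L^2(\R^d).
\end{equation}
Throughout, all functions are radial and
\[
d\ge2,\qquad \frac{2d}{2d-1}<\al<2.
\]
In this range \eqref{eqn} is locally well-posed \cite{gw}. Put $q=2+\si$. The flow conserves the mass and, when it is finite, the energy:
\[
M(u)=\int|u|^2dx,\qquad E(u)=\frac12\int|H^{1/2}u|^2dx-\frac1q\int|u|^qdx.
\]
Its symmetries are phase rotation, time translation, time reversal $u\mapsto\bar u(-t)$, and the scaling $u\mapsto\la^{-d/2}u(t/\la^\al,x/\la)$. For a solution with maximal lifespan $(T_-,T_+)$ we write
\[
S(I)=\int_I\int|u|^q\,dx\,dt.
\]
We say that $u$ \emph{blows up forward} if $S([t_0,T_+))=\infty$. Otherwise $T_+=\infty$ and $u$ scatters, that is, $e^{itH}u(t)$ converges in $L^2$. The backward notions are analogous. Thus blowup includes global solutions which do not scatter. An example is $e^{it}Q$, where $Q>0$ is the ground state of
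\[
HQ+Q=Q^{1+\si}.
\]
We call the images of $e^{it}Q$ under the symmetries \emph{solitary waves}.

Cho, Hwang, Kwon and Lee \cite{chkl} proved a profile decomposition for $e^{-itH}$ and deduced that there is a blowup solution of minimal mass. They worked with a Hartree nonlinearity and noted that their arguments apply to \eqref{eqn}. Their method identifies neither the minimal mass nor the solutions which attain it. Our aim is to list all of these solutions.

For $\al=2$ the list consists of the solitary waves and their pseudoconformal images. This is due to Merle \cite{mer} for finite time blowup in $H^1$, to Killip, Li, Visan and Zhang \cite{klvz} for global radial $H^1$ solutions in $d\ge4$, and to Dodson \cite{do2} in $L^2$ for $d\le15$. Ma, Miao and Zheng \cite{mmz} recently treated the Hartree equation with $\al=2$. These classifications use the pseudoconformal symmetry. Without it, uniqueness of minimal mass blowup was proved in the energy space by Rapha\"el and Szeftel \cite{rs} for an inhomogeneous Schr\"odinger equation, and by Martel, Merle and Rapha\"el \cite{mmr} for the critical KdV equation.

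For fractional dispersion, minimal mass blowup solutions of half-wave equations were constructed in \cite{klr,gl}. Dinh \cite{dinh} showed that finite energy solutions of \eqref{eqn} which blow up in finite time with the mass of $Q$ have $Q$ as their profile. For blowup at larger mass see \cite{bhl,lan,nd,zhao}.

\subsubsection*{\textbf{Rigidity}}
Let $D_hf=e^{dh/2}f(e^hx)$, and set
\[
\cO=\{e^{i\gamma}D_hQ:\gamma,h\in\R\},\qquad \delta(f)=\operatorname{dist}_{L^2}(f,\cO).
\]
Our first theorem holds in every dimension.

\begin{thm}\label{rigid}
Let $u$ be a radial solution of \eqref{eqn} with $M(u)\le M(Q)$ which blows up forward. Then $M(u)=M(Q)$ and $\delta(u(t))\to0$ as $t\to T_+$. If $u$ also blows up backward, it is a solitary wave.
\end{thm}

\subsubsection*{\textbf{Blowup phenomena}}
The next solution takes the place of the pseudoconformal one.

\begin{thm}\label{exist}
There is a radial solution $u_*\in C((-\infty,0);H^{\al/2})$ of \eqref{eqn} with $M(u_*)=M(Q)$ and $E(u_*)>0$. It scatters backward, and for a real function $\gamma(t)$,
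\[
e^{-i\gamma(t)}|t|^{d/\al}u_*(t,|t|^{2/\al}x)\to Q\quad\text{in }H^{\al/2}\text{ as }t\nearrow0.
\]
In particular $\|H^{1/2}u_*(t)\|_{L^2}\sim|t|^{-1}$ as $t\nearrow0$.
\end{thm}

Our main result is the classification.

\begin{thm}\label{main}
Assume $d<2\al$, that is, $d=2$ and $\frac43<\al<2$, or $d=3$ and $\frac32<\al<2$. Let $u$ be a maximal radial $L^2$ solution of \eqref{eqn} with $M(u)\le M(Q)$. Then exactly one of the following holds.
\begin{enumerate}
\item $u$ is global and scatters in both directions.
\item $u$ is a solitary wave.
\item $u=u_*$ up to the symmetries of \eqref{eqn}.
\end{enumerate}
\end{thm}

So every minimal mass blowup solution has finite energy, and there is only one blowup rate. To our knowledge this is the first such classification in $L^2$ for an equation without pseudoconformal symmetry. Slightly above the threshold we obtain, in every dimension, the following.

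\begin{cor}\label{above}
For each $\eta>0$ there is $\eta'>0$ such that every radial solution with $M(u)\le M(Q)+\eta'$ which blows up forward satisfies $\limsup_{t\to T_+}\delta(u(t))\le\eta$.
\end{cor}

The condition $d<2\al$ says that $F$ is $C^2$. It enters only through Proposition \ref{action}, and we do not prove uniqueness of $u_*$ for $d\ge2\al$. We treat the power nonlinearity, and not the Hartree one, because we rely on the uniqueness and nondegeneracy of $Q$ proved by Frank, Lenzmann and Silvestre \cite{fls}.

\subsubsection*{\textbf{Method}}
The proof has three parts. The first is a virial estimate localized in the spectrum of the generator of dilations. It is scale invariant, so it needs no information on the frequency scale of the solution. Functions of this generator were used as propagation observables by Soffer \cite{sof} and Liu and Soffer \cite{ls}. The error terms are controlled by a version of Dodson's long-time Strichartz estimate \cite{do1}.

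The second part is a virial estimate near $Q$. In the work of Merle and Rapha\"el \cite{mr} such an estimate rests on a spectral property of a quadratic form. We average the form along the linearized flow instead. The average is positive even if there are internal modes, embedded eigenvalues or threshold resonances.

These two parts show that the distance to $\cO$ is of order $1/s$ on average, in the renormalized time $s$. This is the borderline rate, and we have no energy with which to improve it. The third part uses the action of the linearized flow, a conserved form equivalent to the $L^2$ norm. A compact correction of the action is an adiabatic invariant of the nonlinear flow. This forces the solution to follow a formal expansion to high order. The expansion and the modulation argument follow the pattern of \cite{rs,klr}.

Section 2 contains the scale invariant virial estimate. Section 3 deals with the linearized flow and Section 4 with the nonlinear flow near $Q$. The theorems are proved in Section 5, and two auxiliary lemmas in the appendix.

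\section{Strichartz and virial estimates}

We write $\|f\|=\|f\|_{L^2}$ and $\ip fg=\operatorname{Re}\int f\bar g$. Operators on $L^2$ are only required to be real linear. Let $\La=\frac d2+x\cdot\nabla$ and $A=-i\La$, so that $D_h=e^{ihA}$. Put
\[
r=\frac{2d}{d-\al},\qquad X=L^\infty_tL^2_x\cap L^2_tL^r_x,\qquad X'=L^1_tL^2_x+L^2_tL^{r'}_x.
\]
H\"older's inequality gives
\begin{equation}\label{holder}
\||f|^\si g\|_{r'}\le\|f\|^\si\|g\|_r,\qquad \|f\|_q^q\le\|f\|^\si\|f\|_r^2.
\end{equation}

\subsection{Preliminaries}
The next two lemmas are proved in the appendix.

\begin{lem}\label{str}
If $iw_t=Hw+G$ on $I\ni t_0$, then $\|w\|_{X(I)}\lesssim\|w(t_0)\|+\|G\|_{X'(I)}$.
\end{lem}

Since $X\subset L^q_{t,x}$ and $L^{q'}_{t,x}\subset X'$, the usual local theory holds (see \cite{gw}). It includes Lipschitz stability in $X(I)$ when $S(I)<\infty$, and persistence of $H^{\al/2}$ regularity with conservation of energy. For $M(u)\le M(Q)$ it gives $\|u\|_{X(I)}^2\lesssim1+S(I)$.

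Let $m_0$ be the supremum of those $m$ for which $S(T_-,T_+)$ is uniformly bounded over radial solutions of mass at most $m$. Then $0<m_0\le M(Q)$.

\begin{lem}\label{ps}
Let $u_n$ be solutions with $\limsup M(u_n)\le m_0$, and suppose that $S$ tends to infinity on both sides of the times $t_n$. Then, for some $h_n$, a subsequence of $D_{h_n}u_n(t_n)$ converges in $L^2$. The limit is the datum of a solution of mass $m_0$ which blows up in both directions.
\end{lem}

In particular such a solution exists. Moreover, a solution of mass $m_0$ which blows up forward is precompact in $L^2$ modulo dilations on $[t_0,T_+)$.

We use the following facts from \cite{fls}. The ground state is smooth, lies in $H^{\al+1}$, and satisfies $Q\sim\langle x\rangle^{-d-\al}$. The sharp Gagliardo--Nirenberg inequality gives $E(f)\ge0$ for $\|f\|\le\|Q\|$, with equality for radial $f\neq0$ only if $f\in\cO$. With $V=Q^\si$, the operator
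\[
L_+=H+1-(1+\si)V
\]
is invertible on radial functions. The operator $L_-=H+1-V$ is nonnegative, with kernel $\R Q$.

\begin{lem}\label{coer}
If $f\in H^{\al/2}$, $\|f\|\le\|Q\|$ and $\delta(f)\ge\eta>0$, then $E(f)\gtrsim_\eta\|f\|_q^q$.
\end{lem}

\begin{proof}
Otherwise, after dilation, there are such $f_n$ with $\|f_n\|_q=1$ and $E(f_n)\to0$. They are bounded in $H^{\al/2}$, and the radial embedding into $L^q$ is compact. A weak limit $f$ is therefore nonzero, with $E(f)\le0$ and $\|f\|\le\|Q\|$. Hence $f\in\cO$ and the convergence is strong in $L^2$, a contradiction.
\end{proof}

\subsection{Functions of the generator of dilations}
Below $K,N\ge8$ are dyadic. In the variable $\log|x|$, radial $L^p$ becomes $L^p(\R)$, and $A$ becomes a derivative shifted by an imaginary constant. For $p=r,r'$ the shift has size $\al/2$. By Mikhlin's theorem, $m(A/K)$ is bounded on $L^r$ and $L^{r'}$, uniformly in $K$, if $m$ is holomorphic on $|\operatorname{Im}y|<\frac12$ and $|m|+\langle y\rangle|m'|\lesssim1$ there.

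Suppose also that $m$ is real on $\R$. Scaling gives $H^{1/2}m(A/K)=m((A-i\al/2)/K)H^{1/2}$. Hence a solution of $iw_t=Hw+G$ on $I=[t_-,t_+]$ satisfies
\begin{equation}\label{id}
\ip{m(A/K)w}{w}\Big|_{t_-}^{t_+}=\int_I\ip{m_K^\sharp(A)H^{1/2}w}{H^{1/2}w}-2\ip{iG}{m(A/K)w}\,dt,
\end{equation}
where $m^\sharp_K(\tau)=2\operatorname{Im}m((\tau+i\al/2)/K)$. For $m=\arctan$,
\begin{equation}\label{arctan}
m_K^\sharp(\tau)=\frac12\log\frac{\tau^2+(K+\al/2)^2}{\tau^2+(K-\al/2)^2}\ge\frac{\al K}{\tau^2+(K+\al/2)^2}.
\end{equation}
With Lemma \ref{str} this gives
\begin{equation}\label{smooth}
K^{-1/2}\|\langle A/K\rangle^{-1}H^{1/2}w\|_{L^2_{t,x}}\lesssim\|w(t_0)\|+\|G\|_{L^2L^{r'}}.
\end{equation}
These formulas are first proved for $e^{-\eta H}w$. Estimate \eqref{smooth}, applied to differences, lets $\eta\to0$ in \eqref{id} for the functions $m$ used below.

Define
\[
P_K=K(K+\La)^{-1}=K\int_0^\infty e^{-Kh}D_{-h}\,dh,\qquad T_K=1-P_K.
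\]
Then $\La P_K=KT_K$ and $[T_K,H]=-\al K^{-1}P_KHP_K$. We also use
\[
g(y)=\frac12\Big(\arctan y-\frac y{1+y^2}\Big),\qquad g'(y)=\frac{y^2}{(1+y^2)^2}.
\]
Note that $g(A/K)=T_K^*g_0(A/K)T_K$, where $g_0=(1+y^{-2})g$ satisfies the Mikhlin condition above.

For the rest of this section, $u$ is a solution with $0<M(u)\le M(Q)$ which is precompact modulo dilations on an interval $I_0$. We fix $\frac12<\theta<1$. Constants may depend on $u$ and $\theta$, but not on $K$ or on $I=[t_-,t_+]\subset I_0$. Put
\[
\delta_I=\delta(u(t_-))+\delta(u(t_+)),\qquad \Sigma=(1+S(I))^{1/2},
\]
\[
U_K=\|T_Ku\|_{L^2(I;L^r)},\qquad Y_K=\|T_KF(u)\|_{L^2(I;L^{r'})}.
\]

\begin{lem}\label{long}
$U_K+Y_K\lesssim\delta_I+K^{-\theta}\Sigma$.
\end{lem}

\begin{proof}
Let $Z_K^2=K^{-1}\int_I\ip{g'(A/K)H^{1/2}u}{H^{1/2}u}dt$. By \eqref{holder} and \eqref{smooth}, $U_K+Y_K+Z_K\lesssim\Sigma$ and
\begin{equation}\label{pieces}
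\|1_{|A|\le8}H^{1/2}u\|_{L^2_{t,x}}\lesssim\Sigma,\qquad \|1_{N\le|A|\le2N}H^{1/2}u\|_{L^2_{t,x}}\lesssim N^{1/2}Z_N.
\end{equation}
Since $\La Q\in L^2$ (Lemma \ref{decay}), we have $\|T_Ku(t_\pm)\|\lesssim\delta_I+K^{-1}$. We prove three inequalities.

First, $g^\sharp_K(\tau)=\al K^{-1}g'(\tau/K)+O(K^{-3}\langle\tau/K\rangle^{-2})$. So \eqref{id} and \eqref{smooth} give
\begin{equation}\label{e1}
Z_K^2\lesssim\delta_I^2+U_KY_K+K^{-2}\Sigma^2.
\end{equation}

Second, let $\psi$ solve $i\psi_t=H\psi+f$, $\psi(t_+)=0$, with $\|f\|_{L^2L^{r'}}=1$. Pair $\psi$ with
\[
(i\partial_t-H)T_Ku=-T_KF(u)-\al K^{-1}P_KHP_Ku.
\]
The last term contributes a multiple of $K^{-1}\int(H^{1/2}P_Ku,H^{1/2}P_K^*\psi)_{L^2}\,dt$. When $P_K$ or $P_K^*$ is commuted past $H^{1/2}$, it becomes a multiplier of size $\langle A/K\rangle^{-1}$. Split the spectrum of $A$ into $|A|\le8$, dyadic pieces below $K$, and $|A|>K$. Use \eqref{smooth} for $\psi$, and \eqref{pieces} and the definition of $Z_K$ for $u$. By duality,
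\begin{equation}\label{e2}
U_K\lesssim\delta_I+Y_K+\sum_{N\le K}\frac NKZ_N+K^{-1}\Sigma.
\end{equation}

Third, up to an error small in $L^2$, each $u(t)$ is a dilate of one of finitely many test functions. The norm $\||x|^{\al/2}|f|^\si\|_{2d/\al}$ is dilation invariant. Hence, for every $\eta>0$ and uniformly in $t$ and $h$,
\[
\||D_hu|^\si f\|_{r'}\le\eta\|f\|_r+C_\eta\||x|^{-\al/2}f\|.
\]
On radial functions $|x|^{-\al/2}H^{-1/2}$ is a function of $A$. Its modulus is
\[
2^{-\al/2}\big|\Gamma(\tfrac{d-\al}4+\tfrac{i\tau}2)/\Gamma(\tfrac{d+\al}4+\tfrac{i\tau}2)\big|\sim\langle\tau\rangle^{-\al/2}.
\]
For $f=u-D_{-h}u$, $h>0$, we deduce
\[
\||x|^{-\al/2}f\|\lesssim\|\langle A\rangle^{-\al/2}\min(1,h\langle A\rangle)H^{1/2}u\|.
\]
Also $\|f\|_r\lesssim e^h(1+Kh)\|T_Ku\|_r$, because $(1-D_{-h})P_K=K\int_0^hD_{-h'}T_K\,dh'$. We insert these bounds in
\[
T_KF(u)=K\int_0^\infty e^{-Kh}\big(F(u)-e^{\al h}F(D_{-h}u)\big)dh
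\]
and use \eqref{pieces}. For every $\eta>0$ we obtain
\begin{equation}\label{e3}
Y_K\le\eta U_K+C_\eta\Big(K^{-1}\Sigma+\sum_N\min(1,N/K)N^{-(\al-1)/2}Z_N\Big).
\end{equation}

Now let $c_K=\delta+K^{-\theta}\Sigma$ with any $\delta>\delta_I$. Let $U,Y,Z$ be the suprema over $K$ of $U_K/c_K$, $Y_K/c_K$, $Z_K/c_K$. They are finite. From \eqref{e1} and \eqref{e2}, $U+Z\lesssim1+Y$. In \eqref{e3} use $Z_N\lesssim\Sigma$ for $N\le N_0$, and $\min(1,N/K)c_N\le c_K$ for $N>N_0$. Since $\al>1$, a large $N_0$ gives $Y\le\eta(U+Z)+C_\eta'$. Taking $\eta$ small bounds $U$ and $Y$.
\end{proof}

\begin{prop}\label{virial}
For each $\eta>0$ and all $K\ge K_0(u,\eta)$,
\[
S\big(I\cap\{\delta(u)\ge\eta\}\big)\lesssim_\eta\delta_I+K\delta_I^2+K^{1-2\theta}(1+S(I)).
\]
\end{prop}

\begin{proof}
Apply \eqref{id} to $\mathcal V=K\ip{\arctan(A/K)u}{u}$, and let $v=P_Ku$. By \eqref{arctan}, the linear term in $\mathcal V'$ is at least $\al\|H^{1/2}v\|^2$. The nonlinear term is $-2\ip{F(u)}{iK\arctan(A/K)u}$, and
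\[
iK\arctan(A/K)=P_K^*\La P_K+2iK\,T_K^*g_0(A/K)T_K.
\]
We have $\La v=KT_Ku$ and $\|P_KF(u)-F(v)\|_{r'}\lesssim\|T_KF(u)\|_{r'}+\|T_Ku\|_r$. Also $\ip{F(v)}{\La v}=\frac\al q\|v\|_q^q$. Therefore
\[
2\al\int_IE(v)\,dt\le\mathcal V(t_+)-\mathcal V(t_-)+CK(U_K^2+Y_K^2).
\]
Since $Q$ is real and $\arctan$ is odd, $\mathcal V$ vanishes on $\cO$. Together with $\|K\arctan(A/K)Q\|\le\|\La Q\|$, this gives $|\mathcal V(t_\pm)|\lesssim\delta_I+K\delta_I^2$.

Now $\|v\|\le\|Q\|$, so $E(v)\ge0$. By precompactness, $\|T_Ku\|\le\eta/2$ on $I_0$ for large $K$. Lemma \ref{coer} then gives $E(v)\gtrsim_\eta\|v\|_q^q$ whenever $\delta(u)\ge\eta$. Finally $\int_I\|T_Ku\|_q^q\lesssim U_K^2$ by \eqref{holder}. Lemma \ref{long} completes the proof.
\end{proof}

It follows that
\begin{equation}\label{m0}
m_0=M(Q).
\end{equation}
Indeed, if $m_0<M(Q)$, the blowup solution of Lemma \ref{ps} has $\delta(u)\ge\eta>0$ at all times. Proposition \ref{virial}, with one large $K$, then bounds $S(I)$ independently of $I$.

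\section{Linearized flow}

Let $\cY$ be the class of radial $f$ with $|\La^kf|\lesssim_kQ$ for every $k\ge0$. Note that $\langle x\rangle^2V\to0$ at infinity, since $\si(d+\al)>2$.

\begin{lem}\label{decay}
$Q\in\cY$. If $f\in H^\al$ and $L_\pm f\in\cY$, then $f,Hf\in\cY$.
\end{lem}

\begin{proof}
The kernel of $(H+1)^{-1}$ lies in $L^p$ for $1\le p<d/(d-\al)$ and is $O(|x|^{-d-\al})$ \cite[Appendix C]{fls}. So $(H+1)^{-1}$ is bounded on $QL^\infty$. Suppose $L_\pm f=g\in QL^\infty$. Repeated use of Young's inequality shows that $f$ is bounded. Split $V$ into a compactly supported part and a small part. A Neumann series then gives $f\in QL^\infty$.

The operator $(H+1)^{-1}$ preserves the domain of $\La$, because $[\La,H]=-\al H$. Since $H^\al\subset H^1$ and $\langle x\rangle V$ is bounded, the equation for $Q$ gives $\La Q\in H^\al$. Scaling gives
\[
L_+\La Q=-\al Q.
\]
Hence $|\La Q|\lesssim Q$ and $|x\cdot\nabla V|\lesssim V$. In the same way, if $L_\pm f=g$ and $\La g\in L^2$, then $\La f\in H^\al$ and
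\[
L_\pm\La f=\La g+\al Hf+c_\pm(x\cdot\nabla V)f,
\]
with $c_+=1+\si$ and $c_-=1$. Induction on $k$, first for $f=\La Q$ and then for general $f$, finishes the proof.
\end{proof}

For $f=f_1+if_2$ put $\cL f=L_+f_1+iL_-f_2$ and $\cG=-i\cL$. The linearization of \eqref{eqn} at $e^{it}Q$ is $f_s=\cG f$. It preserves the symplectic form $\omega(f,g)=\ip{if}g$. Define real $\varphi,\rho\in\cY$ by
\[
L_-\varphi=\La Q,\quad\varphi\perp Q,\qquad L_+\rho=\varphi.
\]
Then $\kappa:=\ip\varphi{\La Q}>0$ and $\ip\rho Q=-\kappa/\al$. So $\omega$ is nondegenerate on the $\cG$-invariant space
\[
\cN=\operatorname{span}\{iQ,\La Q,i\varphi,\rho\}.
\]
Its $\omega$-complement in $L^2$ is
\[
\cX=\{f:f_1\perp Q,\varphi,\ \ f_2\perp\La Q,\rho\}.
\]
Let $\Pi$ be the projection onto $\cX$ along $\cN$. It commutes with $\cG$, and $\Pi^*i=i\Pi$.

As in Weinstein \cite{wei},
\begin{equation}\label{Lcoer}
\ip{\cL f}f\sim\|f\|_{H^{\al/2}}^2\qquad\text{on }\cX\cap H^{\al/2}.
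\end{equation}
Indeed, $L_+\ge0$ on $Q^\perp$, because $Q$ minimizes $E$ at fixed mass. A null vector of this form solves $L_+f_1\in\R Q$, so it is a multiple of $\La Q$. The conditions $f_1\perp\varphi$ and $f_2\perp\rho$ remove $\La Q$ and $iQ$, and the essential spectrum of $L_\pm$ is $[1,\infty)$.

\subsection{The action}
For $\nu>0$ let $\cX_\nu=\{f\in\cX:\cG^2f=-\nu^2f\}$. For a symmetric operator $\cB$ we write $\cB[f]=\ip{\cB f}f$.

\begin{lem}\label{B}
There is a symmetric operator $\cB=1+\cK$ on $L^2$ with these properties.
\begin{enumerate}
\item $\cB=\Pi^*\cB\Pi$, $\cB[f]\sim\|\Pi f\|^2$, and $\cB[e^{s\cG}f]=\cB[f]$.
\item $\cK:L^2\to H^{\al/2}$ and $[\cK,\La]:L^2\to L^2$ are compact.
\item $\cL f=\nu\cB f$ for $f\in\cX_\nu$.
\end{enumerate}
Moreover $\cG$ has a bounded inverse on $\cX$.
\end{lem}

\begin{proof}
Put $\tilde\cL=\Pi^*\cL\Pi+(1-\Pi)^*(1-\Pi)=H+1+\cW$. Here $\cW$ is a multiplication operator of size $V$, plus a finite rank operator built from functions in $\cY$. By \eqref{Lcoer}, $\tilde\cL$ is positive definite. The operator $\tilde\cG=-i\tilde\cL$ commutes with $\Pi$ and equals $\cG$ on $\cX$.

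For real $\mu$, $\mu-\tilde\cG:H^\al\to L^2$ is Fredholm of index zero. It is injective, since $\tilde\cG$ is injective and $\ip{\tilde\cG f}{\tilde\cL f}=0$. Let $R_\mu$ be its inverse, and let $R^0_\mu$ be the inverse when $\cW=0$. A Neumann series for large $\mu$ gives
\[
\|R_\mu\|_{L^2\to H^\gamma}\lesssim\langle\mu\rangle^{-1+\gamma/\al},\qquad 0\le\gamma\le\al.
\]
Define
\[
\tilde\cB=\frac1\pi\int_\R R_\mu^*\tilde\cL R_\mu\,d\mu=\frac1\pi\int_\R\tilde\cL(\mu^2-\tilde\cG^2)^{-1}d\mu .
\]
The integrand equals $\frac i2(R_\mu+R_{-\mu})$, and for $\cW=0$ the integral is the identity. Hence
\[
\tilde\cB-1=\frac1\pi\int_\R R^0_\mu\cW R_\mu\,d\mu.
\]
This integrand is compact from $L^2$ to $H^{\al/2}$, with norm $O(\langle\mu\rangle^{-3/2})$. The same holds for its commutator with $\La$. Indeed, $[\La,\cW]$ has the same form as $\cW$, and $[\La,R_\mu]=R_\mu[\La,\tilde\cG]R_\mu$ obeys the same bounds as $R_\mu$.

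The first formula shows that the form of $\tilde\cB$ is positive and invariant under $e^{s\tilde\cG}$. Being a compact perturbation of the identity, it is coercive. Take $\cB=\Pi^*\tilde\cB\Pi$. Property (3) follows from the second formula.
\end{proof}

Thus $e^{s\cG}$ is an orthogonal group on $\cX$ for the inner product given by $\cB$. Let $\mathbb B$ be the closed unit ball for this inner product. Let $\cX_p$ be the closed span of the spaces $\cX_\nu$.

The quadratic part of $F$ at $Q$ is
\[
N_2(f)=\tfrac\si2Q^{\si-1}\big((1+\si)f_1^2+f_2^2+2if_1f_2\big).
\]
We write $N_2(f,g)$ for its polarization. The form $\ip{N_2(f,g)}h$ is symmetric in $f,g,h$. Define the bounded quadratic form
\[
\cQ(f)=\al\|f\|^2-2\ip{N_2(f)}{\La Q}=\al\|f\|^2-\int(\al V+x\cdot\nabla V)\big((1+\si)f_1^2+f_2^2\big)dx.
\]
Differentiating $\ip{\cL D_hf}{D_hf}$ at $h=0$ gives
\begin{equation}\label{Qid}
\cQ(f)=\al\ip{\cL f}f-2\ip{\cL f}{\La f}\qquad\text{if }f\in H^\al,\ \La f\in L^2.
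\end{equation}
For a function $\Theta$ on $\cX$ we write
\[
[\Theta]_\ell(f)=\frac1\ell\int_0^\ell\Theta(e^{s\cG}f)\,ds.
\]

\begin{lem}\label{eig}
If $f\in\cX_\nu$, then $\La f\in L^2$. For a finite sum $f=\sum f_\nu$ with $f_\nu\in\cX_\nu$,
\begin{equation}\label{Qmean}
\lim_{\ell\to\infty}[\cQ]_\ell(f)=\al\sum\nu\,\cB[f_\nu].
\end{equation}
The $\nu$ with $\cX_\nu\ne0$ lie in a compact subset of $(0,\infty)$. If $d<2\al$, each $\cX_\nu$ has finite dimension.
\end{lem}

\begin{proof}
The functions $z=f\pm i\nu^{-1}\cG f$ solve $(H-\mu)z=g$, with $\mu=\pm\nu-1$ and $|g|\lesssim_\nu V(|f|+|\cG f|)$. In particular $\widehat g\in H^2$. Let $p=|\xi|$.

If $\mu<0$, division by $p^\al-\mu$ gives $\|z\|+\|\La z\|\lesssim_\mu\|\langle x\rangle^2g\|$. If $\mu>0$, then $\widehat g$ vanishes at $p=\mu^{1/\al}$, because $z\in L^2$. The same bound follows from the one-dimensional Hardy inequality. If $\mu=0$, then $(p\partial_p+\al)\widehat z=p^{1-\al}\partial_p\widehat g$. As $0<\al-1<d/2$, Hardy's inequality gives
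\[
\|(\al-\tfrac d2-\La)z\|\lesssim\|\langle x\rangle^2g\|.
\]
So $\La z\in L^2$ in all cases. Since $\La$ is skew-adjoint, we also have $\|z\|\lesssim_\mu\|\langle x\rangle^2g\|$ in all cases when $d<2\al$. Multiplication by $\langle x\rangle^2V$ is compact from $H^\al$ to $L^2$, so $\cX_\nu$ is then finite dimensional.

Along the linear flow of a finite sum, $2\ip{\cL f}{\La f}=\frac d{ds}\ip{if}{\La f}$ is the derivative of a bounded function. So \eqref{Qid} and Lemma \ref{B}(3) give \eqref{Qmean}. Since $\cQ$ is bounded, $\nu\lesssim1$. By \eqref{Lcoer}, $\nu\gtrsim1$.
\end{proof}

\subsection{Time averages}
By a \emph{local form} of degree $j=1,2,3$ we mean, respectively:
\begin{itemize}
\item $\ip gf$ with $g\in L^2$;
\item $\ip{\cC f}f$, where $\cC$ is a compact operator plus a multiplication operator whose coefficients are continuous and vanish at infinity;
\item $\ip{(1+\cK')f}{iN_2(f)}$ with $\cK':L^2\to H^{\al/2}$ compact. This case is allowed only if $\si>1$, so that $q>3$ and $Q^{\si-1}\in L^{q/(q-3)}$.
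\end{itemize}
A local form $\Theta$ is a bounded $j$-linear form on $L^2\cap L^q$ restricted to the diagonal, and
\begin{equation}\label{unif}
|\Theta(e^{i\gamma}D_hf)-\Theta(f)|\le o(1)\|f\|_{L^2\cap L^q}^j\qquad\text{as }(\gamma,h)\to0.
\end{equation}
Since $\cG+iH$ is bounded, $e^{s\cG}$ satisfies Lemma \ref{str} on bounded intervals. It also inherits the local smoothing estimate in $L^2_sH^{(\al-1)/2}_{\rm loc}$ \cite{cs}. Hence $f\mapsto e^{s\cG}f$ is compact from $L^2$ to $L^2([0,1];L^2_{\rm loc})$ and bounded into $L^q([0,1]\times\R^d)$. It follows that $[\Theta]_1$ is weakly continuous on $\mathbb B$.

\begin{lem}\label{avg}
Let $\Theta$ be a local form. Suppose that $\limsup_\ell[\Theta]_\ell(f)\le c$ for every finite sum $f=\sum f_\nu\in\mathbb B$. Then $\limsup_\ell\sup_{\mathbb B}[\Theta]_\ell\le c$.
\end{lem}

\begin{proof}
The functions $[\Theta]_\ell$, $\ell\ge1$, are uniformly Lipschitz on $\mathbb B$. So the hypothesis extends to $\mathbb B\cap\cX_p$. Take $\ell_k\to\infty$ and $f_k\in\mathbb B$. The ball $\mathbb B$ is compact and metrizable in the weak topology. Along a subsequence, the averages over $0\le s\le\ell_k$ of the point masses at $e^{s\cG}f_k$ converge to an invariant probability measure $\mathfrak m$. Then $[\Theta]_{\ell_k}(f_k)\to\int[\Theta]_1\,d\mathfrak m$.

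Let $g\in\cX$ be $\cB$-orthogonal to $\cX_p$. By Wiener's theorem, the time averages of $\ip{\cB e^{s\cG}f}g^2$ tend to zero for every $f$. By invariance, $\int\ip{\cB f}g^2d\mathfrak m(f)=0$. So $\mathfrak m$ is carried by $\cX_p$. Finally $\int[\Theta]_1d\mathfrak m=\int[\Theta]_\ell\,d\mathfrak m$ for every $\ell$, and Fatou's lemma bounds this by $c$.
\end{proof}

Apply the lemma to the local form $\al\cB[f]-\cQ(f)$. By Lemma \ref{eig} its limiting averages on finite sums in $\mathbb B$ are at most $\al(1-\nu_0)$, for some $0<\nu_0\le1$. Hence, with a constant independent of $\ell$,
\begin{equation}\label{Qpos}
[\cQ]_\ell(f)\gtrsim\|f\|^2\qquad\text{on }\cX,\text{ for all large }\ell.
\end{equation}

\section{Nonlinear flow near the ground state}

Write $u=e^{i\gamma}\la^{-d/2}w(s,x/\la)$ with $ds=\la^{-\al}dt$. Then \eqref{eqn} becomes
\begin{equation}\label{weq}
w_s=-i(Hw+w-F(w))+\frac{\la_s}\la\La w-i(\gamma_s-1)w.
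\end{equation}

\subsection{Approximate profile}
We fix a large even integer $n$. Its size depends only on $d$ and $\al$ and is determined in the proof of Theorem \ref{exist}.

\begin{lem}\label{profile}
There are polynomials $Q_b=Q+ib\varphi+O(b^2)$, with coefficients in $\cY\cap H^\al$, and $\beta(b)=\frac\al2b^2+O(b^4)$, such that $\overline{Q_b}=Q_{-b}$, $M(Q_b)=M(Q)+O(b^n)$, and
\[
\Psi_b:=-i(HQ_b+Q_b-F(Q_b))-b\La Q_b+\beta(b)\partial_bQ_b
\]
is a smooth $\cY$-valued function of small $b$ which vanishes to order $n$ at $b=0$.
\end{lem}

\begin{proof}
For small $b$ the quotient $Q_b/Q$ is uniformly close to $1$. So $F(Q_b)=Q^{1+\si}F(Q_b/Q)$ is smooth in $b$ with values in $\cY$. We keep $\beta$ even and $\overline{Q_b}=Q_{-b}$. Then $\Psi_{-b}=-\overline{\Psi_b}$, and $M(Q_b)$ is even. Start from $Q+ib\varphi$ and $\beta=0$.

Suppose that $\Psi_b$ and $M(Q_b)-M(Q)$ are $O(b^k)$, with $k\ge2$. If $k$ is even, the leading term of $\Psi_b$ is $ib^kf$ with $f$ real. Add $b^kf_k$ to $Q_b$ and $\beta_kb^k$ to $\beta$, where $L_+f_k=f+\beta_k\varphi$. Since $\ip\rho Q\ne0$, we can choose $\beta_k$ to remove the term of order $k$ in the mass.

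If $k$ is odd, the leading term of $\Psi_b$ is $b^kf$ with $f$ real. The identity $2\ip{\Psi_b}{Q_b}=\beta\,\partial_bM(Q_b)$ shows that $f\perp Q$. Add $ib^kf_k$ to $Q_b$, where $L_-f_k=-f$. In both cases we gain one order.

For $k=2$ the conditions are $L_+f_2=N_2(i\varphi)-\La\varphi+\beta_2\varphi$ and $2\ip{f_2}Q=-\|\varphi\|^2$. Pairing with $\La Q$ and using \eqref{Qid},
\begin{equation}\label{beta2}
\kappa\beta_2=\tfrac12\cQ(i\varphi)+\ip{\La\varphi}{\La Q}=\tfrac\al2\kappa.\qedhere
\end{equation}
\end{proof}

\subsection{Modulation}
Let $M(u)=M(Q)$. As long as $\delta(u)$ is small, the implicit function theorem gives absolutely continuous parameters $\la,\gamma,b,a$ such that
\[
w=Q_b+\zeta,\qquad\zeta=a\rho+\ep,\qquad\ep\in\cX.
\]
Put $\varrho=|b|+\|\ep\|$. Expanding the mass and using $\ip Q\ep=0$, we find
\begin{equation}\label{a}
|a|\lesssim\varrho\|\ep\|+|b|^n,\qquad\varrho\sim\delta(u).
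\end{equation}
Let $m_1=\la_s/\la+b$, $m_2=\gamma_s-1$ and $m_3=b_s+\beta(b)$. Then
\begin{equation}\label{zeq}
\zeta_s=\cG\zeta+iR+(m_1-b)\La\zeta-im_2\zeta+m_1\La Q_b-im_2Q_b-m_3\partial_bQ_b+\Psi_b,
\end{equation}
where $R=F(Q_b+\zeta)-F(Q_b)-F'(Q)\zeta$. We have
\[
|R|\lesssim|b|V|\zeta|+Q^{\si-1}|\zeta|^2+1_{\si>1}|\zeta|^{1+\si},\qquad\|R\|_{r'}\lesssim\varrho^{\min(1,\si)}\|\zeta\|_r.
\]
Write $\|f\|_*=\|f\|+\|f\|_r$. The pointwise bound gives $|\ip Rg|\lesssim\varrho\|\zeta\|_*$ when $|g|\lesssim Q$. Applying $1-\Pi$ to \eqref{zeq}, we obtain
\begin{equation}\label{mod}
|m_1|+|m_2|+|m_3|+|a_s|\lesssim\varrho\|\ep\|_*+|b|^n.
\end{equation}

\begin{lem}\label{local}
Fix $\ell\ge1$ and a local form $\Theta$ of degree $j$. Let $\varrho_0$, $b_0$, $\ep_0$ be the values of $\varrho$, $b$, $\ep$ at $s_0$, and put $y=\|\ep_0\|+|b_0|^{n-2}$. If $\varrho_0$ is small, the decomposition persists on $J=[s_0-\ell,s_0+\ell]$. On $J$, as $\varrho_0\to0$,
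\[
\|\ep\|_{X(J)}\lesssim_\ell y,\qquad b=b_0+O_\ell(\varrho_0^2),\qquad\cB[\ep]=\cB[\ep_0]+o(y^2),
\]
\begin{equation}\label{transfer}
\int_{s_0}^{s_0+\ell}\Theta(\ep)\,ds=\ell\,[\Theta]_\ell(\ep_0)+o(y^j).
\end{equation}
In particular $\varrho\sim\varrho_0$ on $J$, with constants independent of $\ell$.
\end{lem}

\begin{proof}
Normalize $t=\gamma=0$ and $\la=1$ at $s_0$. By stability, $u$ stays within $O_\ell(\varrho_0)$ of $e^{it}Q$ in $X$. So the decomposition persists. By \eqref{mod}, the quantities $\la-1$, $\gamma-t$ and $s-s_0-t$ are $O_\ell(\varrho_0)$, and
\[
|b-b_0|\lesssim_\ell b_0^2+\varrho_0\|\ep\|_{X(J)}.
\]
Let $\ep^\sharp(t)=e^{i(\gamma-t)}\la^{-d/2}\ep(s,x/\la)$. This change of variables removes the terms $(m_1-b)\La\ep$ and $-im_2\ep$ from \eqref{zeq}. It changes the potential by $O_\ell(\varrho_0)$ in $L^\infty$. Hence, by \eqref{a} and \eqref{mod},
\[
\|(\partial_t-\cG)\ep^\sharp\|_{X'}\lesssim_\ell\varrho_0^{\min(1,\si)}\|\ep^\sharp\|_X+|b_0|^n.
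\]
Therefore $\|\ep^\sharp-e^{t\cG}\ep_0\|_X=o(y)$. The assertions follow from this, \eqref{unif}, and H\"older's inequality in time, as $j<q$.
\end{proof}

Formula \eqref{transfer} also holds for $\cQ$, which is $\al\cB[\,\cdot\,]$ plus a local form. The proof also shows that a unit interval in $s$ has $S\sim1$.

\begin{prop}\label{locvir}
There are $\ell,\eta_0,c>0$ such that $b(s_0)-b(s_0+\ell)\ge c\,\varrho(s_0)^2$ whenever $M(u)=M(Q)$ and $\delta(u)\le\eta_0$ at time $s_0$.
\end{prop}

\begin{proof}
Let $\xi=w-Q=ib\varphi+\ep+O(\varrho^2)$. Then $\ip\xi{i\La Q}=\kappa b+O(b^3)$, and the mass constraint reads $2\ip\xi Q=-\|\xi\|^2$. Put
\[
N_3=F(Q+\xi)-F(Q)-F'(Q)\xi-N_2(\xi).
\]
We have $|N_3|\lesssim|\xi|^{1+\si}$ if $\si>1$, and $|N_3|\lesssim Q^{-1}|\xi|^q$ if $\si\le1$. In both cases $\ip{N_3}{\La Q}=o(\|\xi\|_*^2)$ by \eqref{holder}. Pair \eqref{weq} with $i\La Q$, and use \eqref{mod} and then \eqref{beta2}. For a fixed $g\in L^2$ we get
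\begin{align*}
\frac d{ds}\ip\xi{i\La Q}&=-\tfrac12\cQ(\xi)-b\ip{\La\xi}{i\La Q}+o(b^2+\|\ep\|_*^2)\\
&=-\tfrac{\al\kappa}2b^2-\tfrac12\cQ(\ep)+b\ip g\ep+o(b^2+\|\ep\|_*^2).
\end{align*}
Since $\cG$ is invertible on $\cX$, we have $[\ip g\cdot]_\ell(f)=O(\|f\|/\ell)$. Choose $\ell$ large and then $\eta_0$ small. Integrate over $[s_0,s_0+\ell]$, and apply Lemma \ref{local} and \eqref{Qpos}.
\end{proof}

\subsection{An adiabatic invariant}

\begin{prop}\label{action}
Assume $d<2\al$. For each $\eta>0$ there are $\ell\ge1$ and a quadratic form $\cB'$ on $\cX$ such that, for $\varrho_0$ small and with the notation of Lemma \ref{local},
\[
\big|\cB'[\ep(s_0+\ell)]-\cB'[\ep(s_0)]\big|\le\eta\,\ell\,\varrho_0\,y^2.
\]
Moreover $\cB'[f]\sim\|f\|^2$ on $\cX$, with constants independent of $\eta$.
\end{prop}

\begin{proof}
Let $\Pi_\nu$ be the $\cB$-orthogonal projection of $\cX$ onto $\cX_\nu$. For a finite set $\Omega$ of frequencies, put
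\[
\cB'=\cB+\sum_{\nu\in\Omega}(\nu-1)\cB\Pi_\nu\Pi=1+\cK'.
\]
This form is the energy on the modes in $\Omega$ and the action on the rest. We have $\cB\cX_\nu=i\cX_\nu$. So Lemma \ref{eig} shows that $\cB'$ has properties (1) and (2) of Lemma \ref{B}, with constants in (1) independent of $\Omega$.

Since $1<\si<2$, we have $F'(Q+\xi)=F'(Q)+F''(Q)\xi+O(|\xi|^\si)$. With \eqref{holder} and \eqref{a}, this gives
\[
\|R-2bN_2(i\varphi,\ep)-N_2(\ep)\|_{r'}\lesssim\varrho^\si\|\ep\|_*+|b|^n.
\]
We differentiate $\cB'[\ep]=\cB'[\zeta]$ using \eqref{zeq}. For $L^2$ solutions the integrated identity is justified by smoothing the datum and the source in this equation. The term $\cG\zeta$ contributes nothing, and $2\ip{\cB'\ep}{\La\ep}=\ip{[\cK',\La]\ep}\ep$. The projections by $\Pi$ of $\La Q_b$, $iQ_b$ and $\partial_bQ_b$ are $O(b)$. Hence, by \eqref{a} and \eqref{mod}, the terms containing $m_k$, $a$ or $\Psi_b$ contribute $O(\varrho_0^2y^2)$. Lemma \ref{local} now yields
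\begin{equation}\label{incr}
\cB'[\ep]\Big|_{s_0}^{s_0+\ell}=\ell b_0[\cC]_\ell(\ep_0)+\ell[\cT]_\ell(\ep_0)+o(\varrho_0y^2),
\end{equation}
with the local forms
\[
\cC(f)=4\ip{\cB'f}{iN_2(i\varphi,f)}-\ip{[\cK',\La]f}f,\qquad\cT(f)=2\ip{\cB'f}{iN_2(f)}.
\]
We compute their limiting averages on a finite sum $f=\sum f_\nu\in\mathbb B$.

For such $f$, $\cC(f)=2\ip{\cB'f}{i\mathcal Pf}$, where $\mathcal P=2N_2(i\varphi,\cdot)+i\La$ is symmetric. Cross terms with different frequencies have mean zero. On $\cX_\nu$ the operator $\cB'$ is a multiple of $\cL$, and along the linear flow
\[
2\ip{\cL f_\nu}{i\mathcal Pf_\nu}=2\ip{\cG f_\nu}{\mathcal Pf_\nu}=\frac d{ds}\ip{\mathcal Pf_\nu}{f_\nu}.
\]
So $[\cC]_\ell(f)\to0$.

Similarly, $\ip{\cL f}{iN_2(f)}=\frac13\frac d{ds}\ip{N_2(f)}f$ has mean zero. The rest of $\cT$ comes from
\[
\cB'f-\cL f=\sum_{\nu\notin\Omega}(1-\nu)\cB f_\nu.
\]
The frequencies are bounded, so $\mathbb B\cap\cX_p$ is bounded in $H^\al\subset L^\infty$. Since $Q^{\si-1}\to0$ at infinity, the set $\{iN_2(f):f\in\mathbb B\cap\cX_p\}$ is precompact in $L^2$. As $\Omega$ exhausts the frequencies, $\sum_{\nu\notin\Omega}\Pi_\nu\Pi$ tends to zero strongly, hence uniformly on this set. So a large $\Omega$ makes $\limsup_\ell|[\cT]_\ell(f)|$ as small as we wish, uniformly in $f$.

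Fix such an $\Omega$, and apply Lemma \ref{avg} to $\pm\cC$ and $\pm\cT$. For large $\ell$,
\[
|[\cC]_\ell(f)|\le\tfrac\eta2\|f\|^2,\qquad|[\cT]_\ell(f)|\le\tfrac\eta2\|f\|^3\qquad\text{on }\cX.
\]
The proposition follows from \eqref{incr}.
\end{proof}

\section{Blowup phenomena}

\subsection*{Proof of Theorem \ref{rigid}}
By \eqref{m0}, $M(u)=M(Q)$. By Lemma \ref{ps}, $u$ is precompact modulo dilations on $[t_0,T_+)$. In this proof we use $\tau=S([t_0,t])\in[0,\infty)$ as the time variable, so that $|I|=S(I)$. Write $\delta=\delta(u)$ and $\mu(I)=\int_I\delta^2d\tau$.

By Lemma \ref{local}, $\delta$ changes by at most a constant factor on a unit interval. Summing Proposition \ref{locvir} gives
\begin{equation}\label{tube}
\mu(I)\lesssim\delta_I\qquad\text{if }\delta\le\eta_0\text{ on }I.
\end{equation}
Cut a general $I$ with $|I|\ge1$ into intervals of length about one. Call such an interval bad if $\delta>\eta_0$ somewhere on it. Then $\delta\gtrsim\eta_0$ on all of it, so Proposition \ref{virial} bounds the number of bad intervals. Applying \eqref{tube} between them, we get, for large $K$,
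\[
\mu(I)\lesssim\delta_I+K\delta_I^2+K^{1-2\theta}|I|.
\]
Suppose $|I|\sim L$ and $\delta_I\lesssim L^{-p}$, with $0\le p\le1$. Take $K\sim L^{(1+2p)/(2\theta)}$ and $\theta$ close to $1$. Then
\begin{equation}\label{mu}
\mu(I)\lesssim_\eta L^{\frac12-p+\eta}\qquad\text{for every }\eta>0.
\end{equation}

Next, an interval of length $L'\ge1$ on which $\delta\le\eta_0$ contains a point where $\delta\lesssim L'^{-3/4}$. Indeed, $\mu\lesssim1$ there by \eqref{tube}. So its first and last thirds contain points where $\delta\lesssim L'^{-1/2}$. Between these points $\mu\lesssim L'^{-1/2}$, again by \eqref{tube}, and the claim follows.

Suppose that every $[L,2L]$, $L$ large, contains a point where $\delta\lesssim L^{-p}$, with $0\le p<\frac12$. Then \eqref{mu} applies to an interval containing $[L,2L]$, and it bounds the number of bad intervals there. So $[L,2L]$ contains an interval of length $\gtrsim L^{\frac12+p-\eta}$ on which $\delta\le\eta_0$. Hence the same hypothesis holds with any exponent below $\frac34(\frac12+p)$. Starting from $p=0$, we reach $p=\frac13$ and then $p=\frac35$.

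Now \eqref{mu} gives $\mu([L,2L])\to0$, so $\delta\to0$. If $u$ also blows up backward, the same argument applies to negative $\tau$. We use \eqref{mu} with $p=\frac35$ and with endpoints in $[-2L,-L]$ and $[L,2L]$. This gives $\mu([-L,L])\to0$. Hence $u(t_0)\in\cO$, and $u$ is a solitary wave. \qed

\subsection*{Proof of Corollary \ref{above}}
Otherwise there are forward blowup solutions $u_n$ with $\limsup M(u_n)\le M(Q)$, and times $t_n$ with $\delta(u_n(t_n))\ge\eta$. We can take $t_n$ so late that $S\ge n$ before $t_n$. Lemma \ref{ps} produces a solution of mass $M(Q)$ which blows up in both directions and whose datum has $\delta\ge\eta$. This contradicts Theorem \ref{rigid}. \qed

\subsection*{Proof of Theorem \ref{exist}}
For large $s$ let $\hat b,\hat\la,\hat t$ solve
\[
\hat b_s=-\beta(\hat b),\qquad\hat\la_s=-\hat b\hat\la,\qquad\hat t(s)=-\int_s^\infty\hat\la^\al\,ds'.
\]
We normalize them by $\hat b=\frac2{\al s}+O(s^{-3})$ and $s^2\hat\la^\al\to1$. Then $s\hat t\to-1$. In this proof we write $b$ for $\hat b$. The approximate solution is
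\[
W(\hat t(s),x)=e^{is}\hat\la^{-d/2}Q_b(x/\hat\la).
\]
In the frame of $W$, the function $Q_b+\zeta$ gives a solution of \eqref{eqn} exactly when
\begin{equation}\label{fixed}
\zeta_s=\cG_b\zeta+i\big(F(Q_b+\zeta)-F(Q_b)-F'(Q_b)\zeta\big)+\Psi_b,
\end{equation}
where $\cG_b=-i(H+1-F'(Q_b))-b\La$.

\begin{lem}\label{growth}
There is $C_0$, independent of $n$, such that solutions of $\zeta_s=\cG_b\zeta$ satisfy $\|\zeta(s)\|\lesssim s_1^{C_0}\|\zeta(s_1)\|$ for $s_0\le s\le s_1$, if $s_0$ is large.
\end{lem}

\begin{proof}
Let $\mathcal D=\partial_s-\cG_b$. Differentiate the definition of $\Psi_b$ with respect to phase, dilation and $b$. Modulo $O(b^{n-1})$ in $L^2$, this gives
\begin{align*}
\mathcal D(iQ_b)&=0,\\
\mathcal D(\La Q_b)&=-\al(iQ_b+b\La Q_b-\beta\,\partial_bQ_b),\\
\mathcal D(\partial_bQ_b)&=-\La Q_b+\beta'\partial_bQ_b.
\end{align*}
Let $p_1,p_2,p_3$ be the values of $\omega(\zeta,Z)$ for $Z=iQ_b$, $\La Q_b$, $\partial_bQ_b$. We have $\frac d{ds}\omega(\zeta,Z)=\omega(\zeta,\mathcal DZ)$. So the vector $\mathbf p=(s^2p_1,sp_2,p_3)$ satisfies
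\[
|\mathbf p_s|\lesssim s^{-1}|\mathbf p|+s^{3-n}\|\zeta\|.
\]

Write $\zeta=c\,iQ_b+\zeta'$ with $\omega(\zeta',\rho)=0$. Note that $\omega(iQ_b,Z)=O(b^{n-1})$ for the three functions $Z$ above. Since they are within $O(b)$ of $iQ$, $\La Q$, $i\varphi$, we get
\[
\|\zeta'\|\lesssim\|\Pi\zeta'\|+|\mathbf p|+b^{n-1}|c|.
\]
Next, $\zeta'_s=\cG_b\zeta'-c_s\,iQ_b+O(b^{n-1}|c|)$. Differentiating the constraint gives $|c_s|\lesssim\|\zeta'\|+b^{n-1}|c|$. By Lemma \ref{B} and $\Pi(iQ_b)=O(b)$,
\[
\Big|\frac d{ds}\cB[\zeta']\Big|\lesssim b\|\zeta'\|^2+b^{n-1}|c|\,\|\zeta'\|.
\]
Hence $\mathcal E=\cB[\zeta']+|\mathbf p|^2+s^{-2}c^2$ satisfies $|\mathcal E_s|\le C\mathcal E/s$. For large $s_0$ the constant $C$ is independent of $n$, because it involves only $Q+ib\varphi$ and $\beta_2$. Since $s^{-2}\|\zeta\|^2\lesssim\mathcal E\lesssim s^4\|\zeta\|^2$, the lemma follows.
\end{proof}

Let $J_k=[k,k+1]$. On $J_k$, Lemma \ref{str} holds for $\partial_s-\cG_b$, as one sees by undoing the scaling. By Lemma \ref{growth}, the solution of $\zeta_s=\cG_b\zeta+G$ given by Duhamel's formula from $s=\infty$ satisfies
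\[
\|\zeta\|_{X(J_k)}\lesssim\sum_{j\ge k}j^{C_0}\|G\|_{X'(J_j)}.
\]
Consider the ball
\begin{equation}\label{ball}
\|\zeta\|_{X(J_k)}\le k^{-n/2}\qquad\text{for all }k\ge s_0.
\end{equation}
On this ball, by \eqref{holder}, the nonlinear term in \eqref{fixed} is Lipschitz from $X(J_k)$ to $X'(J_k)$ with constant $O(k^{-n\min(1,\si)/2})$. We now fix $n$ so that $n\min(1,\si)>2C_0+20$. For large $s_0$, the contraction principle gives a solution of \eqref{fixed} satisfying \eqref{ball}. It is the only one, since by Lemma \ref{growth} any such solution obeys Duhamel's formula from infinity.

Let $u_*$ be the corresponding maximal solution of \eqref{eqn}. It has mass $M(Q)$ and blows up at $t=0$. It is not a solitary wave, so it scatters backward by Theorem \ref{rigid}.

It remains to study the energy. Expanding $E+\frac12M$ at $Q$ gives $E(Q_b)=\frac\kappa2b^2+O(b^3)$. Hence $E(W(t))\to E_0:=2\kappa/\al^2$. Let $u_k$ be the solution which equals $W$ at $s=k$. The same contraction argument shows that $u_k\to u_*$ in $X(I)$ for compact intervals $I\subset[\hat t(s_0),0)$. Since $E(u_k)\to E_0$, the $u_k$ are bounded in $L^2(I;H^{\al/2})$. So $u_*$ has finite energy at some time, hence at all times, and $E(u_*)\le E_0$.

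On the other hand, the Gagliardo--Nirenberg inequality gives, for small $\|\zeta\|$,
\[
\hat\la^\al E(u_*)=E(Q_b+\zeta)\ge E(Q_b)+\tfrac14\|H^{1/2}\zeta\|^2-C\|\zeta\|.
\]
By \eqref{ball}, we conclude that $E(u_*)=E_0$ and $\|H^{1/2}\zeta\|\to0$. As $\hat\la^\al/\hat t^2\to1$, the theorem follows. \qed

\subsection*{Proof of Theorem \ref{main}}
The three cases exclude each other. Suppose that $u$ is in neither of the first two. After time reversal we may assume that it blows up forward. By Theorem \ref{rigid}, $M(u)=M(Q)$, the decomposition of Section 4 holds for all large $s$, and $0<\varrho\to0$.

Summing Proposition \ref{locvir} from $s$ to infinity, and using Lemma \ref{local}, we get
\[
b(s)\gtrsim\varrho(s)^2+\int_s^\infty\varrho^2\,ds',\qquad b(s')\lesssim b(s)\quad\text{for }s'\ge s.
\]
Proposition \ref{locvir} also gives $b(s+\ell)\le b(s)-cb(s)^2$. Hence $0<b\lesssim1/s$. By the Cauchy--Schwarz inequality on dyadic intervals,
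\begin{equation}\label{apriori}
\varrho(s)^2\lesssim\frac1s,\qquad\int_s^{s'}\varrho\lesssim1+\log\frac{s'}s.
\end{equation}

Now take $\cB'$ and a new $\ell$ from Proposition \ref{action}. For large $s$,
\[
\cB'[\ep(s)]\le(1+C\eta\ell\varrho(s))\,\cB'[\ep(s+\ell)]+C\ell\,b(s)^{2n-4},
\]
with $C$ independent of $\eta$. By \eqref{apriori}, if $\eta$ is small, the product of the factors $1+C\eta\ell\varrho$ between $s$ and $s'$ is $O((s'/s)^{1/4})$. We iterate to infinity. The boundary term vanishes, because $\|\ep(s')\|^2\lesssim1/s'$. Therefore
\[
\|\ep(s)\|^2\lesssim\int_s^\infty(s'/s)^{1/4}b(s')^{2n-4}ds'\lesssim b(s)^{2n-6}.
\]
By \eqref{a}, \eqref{mod} and Lemma \ref{local}, it follows that
\[
\|\zeta(s)\|\lesssim b(s)^{n-3},\qquad\int_s^{s+1}(|m_1|+|m_2|+|m_3|)\,ds'\lesssim b(s)^{n-2}.
\]

Let $\Phi$ be a primitive of $-1/\beta$. Then $\Phi(b)_s=1-m_3/\beta(b)$, while $\Phi(\hat b)_s=1$. After a shift of $s$, we have $\Phi(b)=\Phi(\hat b)+O(s^{5-n})$, and so $b=\hat b+O(s^{3-n})$. Integrate the equations for $\la$ and $\gamma$. After applying a scaling and a phase rotation to $u$, we obtain
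\[
\la/\hat\la=1+O(s^{4-n}),\qquad\gamma=s+O(s^{3-n}).
\]
In particular $T_+$ is finite, and we translate it to $0$. Then $t(s)=\hat t(s)+O(s^{3-n})$, so $t(s)=\hat t(s')$ with $s'=s+O(s^{5-n})$. Consequently
\[
\|u(\hat t(s))-W(\hat t(s))\|\lesssim s^{5-n}.
\]
By stability, the same bound holds in $X(J_k)$ in the frame of $W$. Thus $u$ gives a solution of \eqref{fixed} which satisfies \eqref{ball} for large $s_0$. By the uniqueness proved above, $u=u_*$. \qed

\appendix
\section{}

\begin{proof}[Proof of Lemma \ref{str}]
By \cite{gw} (see also \cite[Lemma 2.1]{chkl}), $\|e^{-itH}f\|_{L^2L^r}\lesssim\|f\|$ for radial $f$, because $(2d-1)(\frac12-\frac1r)=\frac{(2d-1)\al}{2d}>1$. By duality and Minkowski's inequality, only the retarded estimate from $L^2L^{r'}$ to $L^2L^r$ remains. For $d\ge3$ it follows from \cite[Theorem 1.3]{glny}. The following variant of that proof covers $d=2$ as well.

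By Littlewood--Paley theory and scaling, we may replace $e^{-itH}$ by its smooth localization $U(t)$ to frequencies $|\xi|\sim1$. Make a Whitney decomposition of $\{t'<t\}$ into squares $J\times J'$. Their side and their distance from the diagonal are comparable to a dyadic number $R$. It suffices to show, for some $c>0$, that
\[
\Big|\Big(\int_JU(t)^*G\,dt,\int_{J'}U(t')^*G'\,dt'\Big)_{L^2}\Big|\lesssim\min(R,R^{-c})\|G\|_{L^2(J;L^{r'})}\|G'\|_{L^2(J';L^{r'})}.
\]
For $R\le1$ this is Bernstein's inequality. Let $R>1$. If $G$ and $G'$ are both supported in $|x|\le c'R$ with $c'$ small, non-stationary phase gives any power of $R^{-1}$.

So we may assume that $G$ is supported in $|x|\ge c'R$. On radial functions, the kernel of $U(t)U(t')^*$ is $O(R^{1-d}|t-t'|^{-1/2})$ when both radii exceed $c'R$. This follows from the asymptotics of Bessel functions and van der Corput's lemma. Interpolation with the $L^2$ bound gives the $L^{r'}\to L^r$ bound $(R^{1-d}|t-t'|^{-1/2})^{\al/d}$ in this region. Hence
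\[
\Big\|\int_JU(t)^*G\,dt\Big\|^2\lesssim R^{1-\frac{(2d-1)\al}{2d}}\|G\|_{L^2(J;L^{r'})}^2.
\]
The exponent is negative, and the other factor is bounded by the homogeneous estimate.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ps}]
This is the argument of \cite[Proposition 2.1]{tvz}. It uses only small data theory, stability, and a linear profile decomposition. The decomposition is supplied by \cite[Theorem 1.1]{chkl}: along a subsequence, $u_n(t_n)$ is a sum of dilated and freely evolved profiles with orthogonal parameters, plus a remainder whose free evolution is small in $L^q_{t,x}$, and the masses decouple.

Suppose every profile has mass less than $m_0$. Then the nonlinear profiles scatter, and their values of $S$ are summable. By orthogonality, their sum plus the free evolution of the remainder is an approximate solution. Stability then bounds $S$ for $u_n$, a contradiction. So there is a single profile, of mass $m_0$, and the remainder tends to zero in $L^2$. If its time parameter diverged, small data theory would bound $S$ on one side of $t_n$. Hence $u_n(t_n)$ converges modulo dilations. By stability, the limit solution blows up in both directions.
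\end{proof}

\end{document}
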